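# Heat kernels, Green functions and the Harnack inequality for isotropic unimodal Lévy processes without scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided estimates of the heat kernel, the Dirichlet heat kernel and the Green function for every isotropic unimodal Lévy process that is not compound Poisson. In particular, they hold for every subordinate Brownian motion with unbounded Laplace exponent. No scaling or regularity of the Lévy density is assumed, the constants do not depend on the process, and the domain need only be $C^{1,\mathrm{Dini}}$. We deduce an explicit necessary and sufficient condition for the scale-invariant Harnack inequality. We also prove the conjecture of Bogdan, Grzywny and Ryznar on the mean exit time of isotropic Lévy processes from a ball.

## 1. Introduction

Let $X$ be an isotropic Lévy process in $\mathbb R^d$, $d\ge1$, with characteristic exponent
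$$\psi(\xi)=\sigma^2|\xi|^2+\int(1-\cos\xi\cdot z)\,\nu(dz).$$
We always assume that $\psi$ is unbounded, that is, $\sigma>0$ or $\nu$ is infinite. The process is *unimodal* if $\nu$ has a radial nonincreasing density $\nu(|z|)$. Every subordinate Brownian motion is unimodal. Put
$$K(r)=\frac1{r^2}\Big(d\sigma^2+\int_{|z|<r}|z|^2\nu(dz)\Big),\quad L(r)=\nu(\{|z|\ge r\}),\quad h=K+L,\quad V=h^{-1/2}.$$
For unimodal $X$, let $p(t,r)$ be the transition density at distance $r$. For an open set $D$, let $\tau_D$, $p_D$ and $G_D$ be the exit time, the Dirichlet heat kernel and the Green function. Put
$$\delta(x)=\operatorname{dist}(x,D^c),\qquad \Psi(t,x)=1\wedge\frac{V(\delta(x))}{\sqrt t}.$$

### Previous results

Kim and Mimica [KM14] obtained sharp estimates of $G_D$ in bounded $C^{1,1}$ sets for subordinate Brownian motions. Their Laplace exponent is a complete Bernstein function whose derivative satisfies scaling conditions. Later work enlarged the class of processes but kept scaling or regularity hypotheses.

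* **Free heat kernel.** Two-sided estimates are known under weak scaling [BGR14a, Mi] and for slowly varying exponents with regular Lévy density [GRT, CKK]. The general bounds $ct\nu(r)e^{-Cth(r)}\le p(t,r)\le Ctr^{-d}K(r)$ of [GRT] do not match.
* **Dirichlet heat kernel and Green function.** Estimates under weak scaling are in [CKS, BGR14b, KM18, GKK]. For low intensity of small jumps, the strongest results are those of Grzywny–Kwaśnicki [GK] (half-spaces) and Cho–Kang–Kim [CKK] ($C^{1,1}$ sets). Both need $\sigma=0$ and a scaling condition on $\nu$, and [CKK] also needs $-\nu'(r)/r$ to be monotone.
* **Boundary decay.** Bogdan, Grzywny and Ryznar [BGR15] proved $\mathbb E_x\tau_{B_R}\ge cV(R)V(R-|x|)$ for unimodal processes satisfying a Harnack-type condition. They conjectured that this holds for all isotropic Lévy processes with $c=c(d)$. Grube and Ros-Oton [GR] treat symmetric operators with symbol comparable to $|\xi|^{2s}$.
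* **Harnack inequality.** Sufficient conditions are in [KM12, G, GK, Ma], and counterexamples are in [GK, Ma]. Malmquist [Ma] asks for a characterization in terms of the jump kernel.

### New results

For $t,\rho>0$, let $N=N(t,\rho)>0$ be the unique solution of
$$\frac{tN}{\rho^2}\Big(d\sigma^2+\int_{|z|<\rho}|z|^2e^{N|z|/\rho}\,\nu(dz)\Big)=1. \tag{1.1}$$
Note that $N\le 1/(tK(\rho))$. Define
$$F_a(t,\rho)=t\nu(\rho)+\rho^{-d}e^{-aN(t,\rho)},\qquad \Phi_a(t,r)=\sup_{\rho\ge r}e^{-ath(\rho)}F_a(t,\rho).$$

**Theorem 1 (free heat kernel).** There is $a_0=a_0(d)\ge1$ such that, for every $a\ge a_0$, every unimodal $X$ and all $t,r>0$,
$$c\,\Phi_a(t,3r)\le p(t,r)\le C\,\Phi_a(c_1t,c_2r).$$
The positive constants depend only on $d$ and $a$.

Fix a nondecreasing $\omega:(0,1]\to[0,\infty)$ with $\int_0^1\omega(s)\,ds/s<\infty$. Call an open set $D$ *$(R,\omega)$-smooth* if each $Q\in\partial D$ is the origin of orthonormal coordinates in which, for $0<|y|<R$,
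$$y_d>|y|\,\omega(|y|/R)\ \Rightarrow\ y\in D,\qquad y_d<-|y|\,\omega(|y|/R)\ \Rightarrow\ y\notin D.$$
Call $D$ *$\gamma$-connected*, where $\gamma\ge1$, if any $x,y\in D$ are joined by a curve of length at most $\gamma|x-y|$ on which $\delta\ge(\delta(x)\wedge\delta(y))/\gamma$. Call $D$ *admissible* if it has both properties and $\operatorname{diam}D\le\gamma R$. Every bounded connected $C^{1,\mathrm{Dini}}$ open set, in particular every bounded $C^{1,1}$ domain, is admissible.

**Theorem 2 (Dirichlet heat kernel).** Let $X$ be unimodal and $D$ admissible. For all $t>0$ and $x,y\in D$ with $r=|x-y|>0$,
$$c\,e^{-Cth(R)}p(C_1t,C_2r)\le\frac{p_D(t,x,y)}{\Psi(t,x)\Psi(t,y)}\le C\,e^{-cth(R)}p(c_1t,c_2r).$$
The constants depend only on $d,\omega,\gamma$. The same holds in a half-space, without the exponential factors.

Without the constants inside $p$, the estimate is false already for Brownian motion in a half-space. Dilating space alone is also not enough. For $\psi(\xi)=\log(1+|\xi|^2)$ and fixed $t<d/2$, we have $p(t,r)\asymp r^{2t-d}$ near $0$. Hence $p_D(t,x,y)/p(t,r)\to1$ as $y\to x$, however small $\Psi(t,x)$ is.

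Next define
$$U(r,s)=\int_0^\infty\frac{p(t,r)}{1+th(s)}\,dt,\qquad U(r)=\int_0^\infty p(t,r)\,dt,\qquad J(r)=\frac{r^d\nu(r)}{h(r)}+e^{-h(r)/K(r)}.$$

**Theorem 3 (Green function).** Let $X$ be unimodal and let $D$ be admissible or a half-space. For distinct $x,y\in D$ put $r=|x-y|$, $r_*=r\vee\delta(x)\vee\delta(y)$ and
$$\Theta=\frac{V(\delta(x))V(\delta(y))}{V(r_*)^2}\asymp1\wedge\frac{V(\delta(x))V(\delta(y))}{V(r)^2}.$$

(a) With constants depending only on $d,\omega,\gamma$,
$$c\,\Theta\,U(Cr,r_*)\le G_D(x,y)\le C\,\Theta\,U(cr,r_*).$$
If $d\ge3$, then $U(\cdot,r_*)$ can be replaced by the free Green function $U(\cdot)$.

(b) If $D$ is admissible and $J(r)\le CJ(2r)$ for small $r$, then, with constants depending on $X$ and $D$,
$$G_D(x,y)\asymp\Theta\,\frac{J(r)}{r^dh(r)}.$$

In the settings of [KM14] and [CKK] one has $r^d\nu(r)\asymp K(r)$ for small $r$, so $J\asymp K/h$. Then (b) gives their Green function formulas for connected $D$.

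**Theorem 4 (Harnack inequality).** For unimodal $X$ the following are equivalent.

(i) There is $C$ such that, for all small $r$, every $u\ge0$ on $\mathbb R^d$ that is harmonic in $B_{2r}$ satisfies $\sup_{B_r}u\le C\inf_{B_r}u$.

(ii) There is $C$ such that, for all small $r$ and all $s\ge r$,
$$J(r)\le CJ(2r)\qquad\text{and}\qquad \nu(s+r)\le C\big[\nu(s+2r)+J(r)\nu(s)\big].$$

The equivalence also holds with "all $r>0$" in both statements.

For example, if $K\ge ch$, then $J\asymp1$ and (ii) holds. If $\sigma=0$ and $\nu(r)=r^{-d}\mathbf 1_{r<1}$, then $J(r)\asymp1/\log(1/r)$. In that case Theorem 3(b) applies, but the Harnack inequality fails: take $s=1-3r/2$.

The last theorem does not need unimodality.

**Theorem 5 (survival probability).** Let $X$ be isotropic, and let $D$ be $(R,\omega)$-smooth with $\operatorname{diam}D\le\gamma R$. For all $t>0$ and $x\in D$,
$$c\,\Psi(t,x)e^{-Cth(R)}\le\mathbb P_x(\tau_D>t)\le C\,\Psi(t,x)e^{-cth(R)},\qquad \mathbb E_x\tau_D\asymp V(R)V(\delta(x)).$$
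The constants depend only on $d,\omega,\gamma$.

Taking $D=B_R$, $\omega(s)=s/2$ and $\gamma=2$ proves the conjecture of [BGR15].

The Harnack and boundary Harnack inequalities are false in this generality, so our proofs avoid them. Boundary decay comes from a Wiener–Hopf bound on motion parallel to the boundary (Section 3). Lower bounds come from chains with an optimized step length (Section 4). Upper bounds come from elementary inequalities for unimodal semigroups (Section 5).

## 2. Preliminaries

In Sections 2–6, constants depend only on $d,\omega,\gamma$ and on the parameters indicated. We write $B_r=B(0,r)$, $y=(y',y_d)$ and $H=\{y_d>0\}$.

The function $h$ decreases continuously and strictly from $\infty$ to $0$, and $h(\lambda r)\ge\lambda^{-2}h(r)$ for $\lambda\ge1$. Dynkin's formula, applied to a smooth cutoff, gives for every stopping time $T$
$$\mathbb P_x(\tau_{B(x,r)}\le T)\le Ch(r)\,\mathbb E_xT. \tag{2.1}$$
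We quote three known estimates, valid for every isotropic $X$:
$$ce^{-Cth(r)}\le\mathbb P_0(\tau_{B_r}>t)\le Ce^{-cth(r)}, \tag{2.2}$$
$$\mathbb P_x(\tau_H>t)\asymp1\wedge V(x_d)/\sqrt t, \tag{2.3}$$
$$\exp\Big(\frac1\pi\int_0^\infty\frac{\log\psi(\lambda\zeta)}{1+\zeta^2}\,d\zeta\Big)\asymp\frac1{V(1/\lambda)}. \tag{2.4}$$
For (2.2) see [GRT, Prop. 5.2]. For (2.3) see [BGR15, Props. 2.4 and 2.6], which rest on [KMR]. The left side of (2.4) is the Laplace exponent of the ladder height process of a coordinate of $X$. So (2.4) follows from [BGR15, Prop. 2.4] and [Be, Prop. III.1].

By (2.3), $\mathbb E_x[t\wedge\tau_H]\le Ct(1\wedge V(x_d)/\sqrt t)$. Apply (2.1) with $T=t\wedge\tau_H$, first for $t=V(r)^2$ and then for $t$ a small multiple of $V(b)^2$. Together with (2.3), this gives
$$\mathbb P_x(\tau_{B(x,r)}\le\tau_H)\le C\frac{V(x_d)}{V(r)},\qquad \mathbb E_x\tau_{\{0<y_d<2b\}}\ge cV(x_d)V(b)\quad(0<x_d<b). \tag{2.5}$$

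Now let $X$ be unimodal. Then $r^d\nu(r)\le CK(r)$, and $p(t,\cdot)$ is nonincreasing [W]. Hence
$$p(t,r)\le Cr^{-d}\,\mathbb P_0(|X_t|\ge r/2). \tag{2.6}$$
By the semigroup property, $p(t,\cdot)$ is continuous on $(0,\infty)$. In Hunt's formula
$$p_D(t,x,y)=p(t,|x-y|)-\mathbb E_x\big[p(t-\tau_D,|X_{\tau_D}-y|);\,\tau_D<t\big],$$
the last term is at most $C\delta(y)^{-d}$, and it is continuous on $D\times D$ by the strong Feller property. Thus $p_D$ is symmetric and continuous off the diagonal. It therefore suffices to prove kernel inequalities almost everywhere.

Let $X^{(\rho)}$ be $X$ with the jumps of size at least $\rho$ removed. It is unimodal. Conditioning on whether such a jump occurs (Meyer's decomposition) gives
$$p_D(t,x,y)\ge e^{-tL(\rho)}p_D^{(\rho)}(t,x,y),\qquad p(t,r)\le p^{(\rho)}(t,r)+t\nu(\rho). \tag{2.7}$$

Finally, replace $(R,\omega,\gamma)$ by $(\theta R,\omega(\theta\,\cdot),\gamma/\theta)$ with $\theta$ small. This lets us assume
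$$\sum_{k\ge0}\omega(2^{-k})\le\varepsilon_0\le1/8, \tag{2.8}$$
where $\varepsilon_0=\varepsilon_0(d)$ is chosen in Section 3.

## 3. Survival near the boundary

In this section $X$ is only assumed isotropic. The point of the next lemma is the factor $b/\rho$, which is the same for all processes.

**Lemma 6.** Let $d\ge2$, $0<\delta\le b\le\rho$ and $x=(0,\delta)$. Let $T$ be a stopping time. Then
$$\mathbb P_x\big(X^d_{\tau_H}>-b,\ |X'_{\tau_H}|>\rho\big)\le C\,\frac{V(\delta)}{V(b)}\,\frac b\rho, \tag{3.1}$$
$$\mathbb E_x\big[V(X_T^d);\ T<\tau_H,\ X_T^d<b,\ |X'_T|>\rho\big]\le CV(\delta)\,\frac b\rho. \tag{3.2}$$

*Proof.* Consider the walk $S_n=X_{n\varepsilon}-X_0$ with step law $\mu$, and put $m=\sum_{n\ge1}\mu^{*n}/n$. The last coordinate of a step has no atoms. Let $\chi$ be the law of $S$ at its first entrance to $H$, and let $\Pi=\sum_{n\ge0}\chi^{*n}$.

The Spitzer–Baxter identity states that $\sum_{n\ge1}\chi^{*n}/n=\mathbf 1_H\,m$. Its usual proof [F, XVIII.3] applies to vector increments: take logarithms in the Wiener–Hopf factorization and separate the two half-spaces. See also [TT]. With $e_\xi(z)=e^{i\xi\cdot z'-\lambda z_d}$, it follows that
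$$k(\xi,\lambda):=1-\int e_\xi\,d\chi=\exp\Big(-\int_H\cos(\xi\cdot z')\,e^{-\lambda z_d}\,m(dz)\Big),\qquad\int e_\xi\,d\Pi=\frac1{k(\xi,\lambda)}.$$

*Step 1: a universal bound on $k$.* Let $G$ be a standard Gaussian vector. Since $\psi(2\xi)\le4\psi(\xi)$,
$$\int\big(e^{-|z|^2/2s^2}-e^{-2|z|^2/s^2}\big)m(dz)\le\mathbb E\sum_{n\ge1}\frac{e^{-n\varepsilon\psi(G/s)}-e^{-4n\varepsilon\psi(G/s)}}n\le\log4.$$
So $m(s\le|z|<2s)\le C$ for all $s$. The measure $m$ is isotropic, and the mean of $\mathbf 1_He^{-\lambda z_d}$ over the sphere $|z|=s$ is at most $C/(\lambda s)$. Therefore
$$0\le\log\frac{k(\xi,\lambda)}{k(0,\lambda)}\le C\sum_{j\in\mathbb Z}\frac{1\wedge4^j|\xi|^2}{\lambda2^j}\le C\frac{|\xi|}\lambda. \tag{3.3}$$

Put $v(b)=1/k(0,1/b)$. If $Z$ is a standard Cauchy variable, then $k(0,\lambda)=\exp\big(\frac12\mathbb E\log(1-e^{-\varepsilon\psi(\lambda Z)})\big)$. By monotone convergence and (2.4),
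$$\lim_{\varepsilon\to0}\sqrt\varepsilon\,v(b)\asymp V(b). \tag{3.4}$$
The indicator of $\{|z'|>\rho\}$ is at most $C$ times the average of $1-\cos\xi\cdot z'$ over $|\xi|\le1/\rho$. So (3.3) with $\lambda=1/b$ gives, for all $b,\rho>0$,
$$\Pi(z_d<b)\le Cv(b),\qquad\Pi(z_d<b,\ |z'|>\rho)\le Cv(b)\,b/\rho. \tag{3.5}$$

*Step 2: proof of (3.1).* Let $Y$ be the position of the walk with step law $\chi$ when its last coordinate first reaches $[\delta,\infty)$. By symmetry, the point at which $x+S$ exits $H$ has the law of $x-Y$. Telescoping gives
$$\mathbb Ee_\xi(Y)=1-k(\xi,\lambda)\int_{z_d<\delta}e_\xi\,d\Pi.$$
Subtracting this from the same identity at $\xi=0$, we get
$$\mathbb E\big[(1-\cos\xi\cdot Y')e^{-\lambda Y_d}\big]\le\big(k(\xi,\lambda)-k(0,\lambda)\big)\,\Pi(z_d<\delta).$$
Take $\lambda=1/b$ and average over $|\xi|\le1/\rho$. By (3.3) and (3.5),
$$\mathbb P(Y_d<2b,\ |Y'|>\rho)\le C\frac{v(\delta)}{v(b)}\frac b\rho.$$
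The process $X^d$ enters $(-\infty,0)$ immediately after $\tau_H$. So the exit point of the walk tends almost surely to $X_{\tau_H}$ as $\varepsilon\to0$. Fatou's lemma and (3.4) give (3.1).

*Step 3: proof of (3.2).* Split the walk at the minimum of its last coordinate and use duality. The expected number of visits of $x+S$ to a set $A$ before leaving $H$ equals
$$\iint\mathbf 1_{\{z_d<\delta\}}\mathbf 1_A(x-z+w)\,\Pi(dz)\,\Pi(dw).$$
Take $A=\{y_d<2b,\ |y'|>\rho\}$. Where the integrand is nonzero, $w_d<2b$ and $|z'|\vee|w'|>\rho/2$. By (3.5), the integral is at most $Cv(\delta)v(2b)\,b/\rho$. Multiply by $\varepsilon$ and apply Fatou's lemma:
$$\mathbb E_x\int_0^{\tau_H}\mathbf 1_A(X_t)\,dt\le CV(\delta)V(b)\,b/\rho.$$

Now start $X$ from a point $z\in H$ with $z_d<b$ and $|z'|>\rho$. Use (2.5) and the symmetry $y'\mapsto2z'-y'$, which preserves $X^d$. They show that the expected time in $A$ before $\tau_H$ is at least $cV(z_d)V(b)$. The strong Markov property at $T$ gives (3.2). ∎

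Put $\Psi^*(t,x)=1\wedge\big[V(\delta(x))\big(t^{-1/2}+V(R)^{-1}\big)\big]$.

**Proposition 7.** Let $D$ be $(R,\omega)$-smooth, $x\in D$, $0<\ell\le R$ and $W=D\cap B(x,\ell)$. For all $t>0$,
$$\mathbb P_x(\tau_D>t)\le C\Psi^*(t,x), \tag{3.6}$$
$$\mathbb P_x(\tau_W>t)\ge c\Psi(t,x)e^{-Cth(\ell)}. \tag{3.7}$$
Moreover, there are constants $c_0,\eta\in(0,1/8]$ such that, for $t_0=c_0V(\ell)^2$,
$$\mathbb P_x\big(\tau_W>t_0,\ V(\delta(X_{t_0}))\ge\eta V(\ell)\big)\ge c\Psi(t_0,x). \tag{3.8}$$

*Proof.* When $\delta=\delta(x)<R/2$, we use the coordinates at a nearest boundary point. In them $x=(0,\delta)$, because $\omega(0+)=0$. Put
$$\rho_k=2^{-k}R,\qquad b_k=\rho_k\,\omega(2^{-k}),\qquad A_k=\{\rho_k/2\le|y|<\rho_k,\ |y_d|\le|y|\,\omega(2^{-k})\}.$$
On $A_k$ we have $|y'|>\rho_k/4$ and $\delta(y)\le Cb_k$. If $d=1$, these sets are empty.

*Proof of (3.6).* Let $\mathbf e$ be an independent exponential time with rate $q=t^{-1}\vee h(R)$, and let $u(y)=\mathbb P_y(\tau_D>\mathbf e)$, with $u=0$ off $D$. For $\beta>0$ put
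$$M=\sup_{y\in D}\frac{u(y)}{V(\delta(y))+\beta}<\infty.$$
Suppose $\delta<R/2$, and let $\tau$ be the exit time from $\{y_d>-\delta\}$. By the strong Markov property, (2.3) and (2.5),
$$u(x)\le CV(\delta)\sqrt q+\mathbb E_x\big[u(X_\tau);\,X_\tau\in D\cap B_R\big].$$
On the last event, $X_\tau$ lies in some $A_k$ with $b_k>\delta$. By (3.1), the expectation is at most
$$CM\sum_{k:\,b_k>\delta}(V(b_k)+\beta)\frac{V(\delta)}{V(b_k)}\,\omega(2^{-k})\le C\varepsilon_0M\,(V(\delta)+\beta).$$
If $\delta\ge R/2$, then trivially $u(x)\le CV(\delta)\sqrt q$. So for small $\varepsilon_0$ we have $M\le C\sqrt q+M/2$. Let $\beta\to0$ and use $\mathbb P_x(\tau_D>t)\le Cu(x)$ to get (3.6).

*Proof of (3.7) for $t\le2t_0$.* If $t\le V(\delta)^2$, apply (2.2) in $B(x,\delta\wedge\ell)$. Otherwise $\delta<\ell/2$. Let $\tau$ now be the exit time from $\{y_d>\delta/2\}$, and let $T=\tau_{D\cap B(x,\ell/2)}$. By (2.3),
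$$c\frac{V(\delta)}{\sqrt t}\le\mathbb P_x(\tau>2t)\le\mathbb P_x(T>t)+\mathbb P_x(\tau_{B(x,\ell/2)}\le t\wedge\tau)+\mathbb E_x\big[\mathbb P_{X_T}(\tau>t);\,T<\tau,\ X_T\in B_R\setminus D\big].$$
By (2.1), the second term on the right is at most $Cc_0V(\delta)/\sqrt t$. In the third term, $X_T$ lies in some $A_k$ with $b_k>\delta/2$. By (2.3) and (3.2), that term is at most $C\varepsilon_0V(\delta)/\sqrt t$. Choosing $c_0$ and $\varepsilon_0$ small gives the claim.

*Proof of (3.8).* By the Markov property and two applications of (3.6),
$$\mathbb P_x\big(\tau_W>2t_0,\ V(\delta(X_{t_0}))<\eta V(\ell)\big)\le C\eta\,\Psi(t_0,x).$$
Compare this with (3.7) at time $2t_0$ and take $\eta$ small.

*Proof of (3.7) for $t>2t_0$.* Apply (3.8) with $\ell/2$ in place of $\ell$. From the point $z$ so reached, keep the process in the ball of radius $\delta(z)\wedge(\ell/2)$. At this radius $h\le Ch(\ell)$, so (2.2) finishes the proof. ∎

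**Proof of Theorem 5.** The lower bound is (3.7) with $\ell=R$. By (3.6), (2.2) and the Markov property at $t/2$,
$$\mathbb P_x(\tau_D>t)\le C\Psi^*(t,x)e^{-cth(R)}.$$
The exponential absorbs the factor $\Psi^*/\Psi\le1+\sqrt{th(R)}$. Integrating in $t$ gives the mean exit time. ∎

## 4. Lower bounds

From now on $X$ is unimodal. In this section $D$ is $(R,\omega)$-smooth and $\gamma$-connected, and it may be unbounded. We allow $D=\mathbb R^d$, in which case $\Psi=1$ and $R$ is arbitrary.

**Lemma 8 (one jump).** If $x,y\in D$ and $|x-y|\le\ell/3$, then
$$p_D(t,x,y)\ge c\,\Psi(t,x)\Psi(t,y)\,t\nu(\ell)\,e^{-Cth(\ell\wedge R)}.$$

*Proof.* Write $X$ as the independent sum of a process $\tilde X$ and a compound Poisson process with Lévy density $g=\frac12(\nu\wedge\nu(\ell))$. Then $\int g\le Ch(\ell)$, $\tilde X$ is unimodal, and $h/2\le\tilde h\le h$. Keeping only paths with exactly one $g$-jump,
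$$p_D(t,x,y)\ge e^{-Cth(\ell)}\int_0^t\!\!\iint\tilde p_D(s,x,w)\,g(z-w)\,\tilde p_D(t-s,z,y)\,dw\,dz\,ds.$$
Restrict $w$ and $z$ to the balls of radius $(\ell\wedge R)/3$ about $x$ and $y$. There $g(z-w)=\nu(\ell)/2$. Now apply (3.7) to $\tilde X$ at both ends. ∎

**Lemma 9 (one diffusive step).** There is a constant $\varepsilon\in(0,1)$ with the following property. Suppose that $\ell\le R$, that $\nu$ vanishes outside $B_{\varepsilon\ell}$, and that $sh(\ell)\ge1$. Then for $x,y\in D$ with $|x-y|\le\ell$,
$$p_D(s,x,y)\ge c\,\Psi(s,x)\Psi(s,y)\,\ell^{-d}e^{-Csh(\ell)}.$$

*Proof.* Rescale space and time so that $\ell=1$ and $h(1)=1$. Then $V(r)=r$ for $r\ge\varepsilon$, and $t\le\mathbb E_0|X_t|^2\le2t$. For $t\ge\varepsilon^2$ we also have $\mathbb E_0|X_t|^4\le Ct^2$.

For such $t$, the Paley–Zygmund and Chebyshev inequalities give $\mathbb P_0(c\sqrt t\le|X_t|\le C\sqrt t)\ge c$. By unimodality, $p(t,c_1\sqrt t)\ge c_1t^{-d/2}$ for some $c_1>0$. Hunt's formula then yields
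$$p_D(t,w,z)\ge\tfrac12c_1t^{-d/2}\quad\text{if } t\ge\varepsilon^2,\ |w-z|\le c_1\sqrt t,\ \delta(z)\ge C_1\sqrt t. \tag{4.1}$$

Let $|w-z|\le3$ and $\delta(w),\delta(z)\ge\eta$. Join $w$ to $z$ by a curve of length at most $3\gamma$ on which $\delta\ge\eta/\gamma$. Divide both the curve and the time $s-2c_0$ into $n=\lceil m_0s\rceil$ equal parts. Each time step $t$ lies in $[1/(4m_0),1/m_0]$.

Take the constant $m_0$ large, and then take $\varepsilon\le\eta\wedge(4m_0)^{-1/2}$. Then (4.1) applies between the balls of radius $c_1\sqrt t/3$ about consecutive division points. Hence
$$p_D(s-2c_0,w,z)\ge c^n\ge e^{-Cs}.$$
By (3.8), the killed process started at $x$ is in $B(x,1)\cap\{\delta\ge\eta\}$ at time $c_0$ with probability at least $c\Psi(s,x)$. The same holds for $y$. The semigroup property completes the proof. ∎

**Lemma 10 (chaining).** Let $\ell\le R$, $n\in\mathbb N$ and $s=t/n$. Suppose that $p_D(s,w,z)\ge\theta\ell^{-d}\Psi(s,w)\Psi(s,z)$ for all $w,z\in D$ with $|w-z|\le\ell$. If $3\gamma|x-y|\le n\ell$, then
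$$p_D(t,x,y)\ge\Psi(t,x)\Psi(t,y)\,\ell^{-d}(c\theta)^ne^{-th(\ell)}.$$

*Proof.* Choose $x=z_0,\dots,z_n=y$ in $D$ with consecutive distances at most $\ell/3$. By (2.8), each $B(z_i,\ell/3)$ contains a ball of radius $\ell/24$ on which $\delta\ge\ell/24$. On that ball $\Psi(s,\cdot)^2\ge ce^{-sh(\ell)}$. Integrate the semigroup identity over these balls for $0<i<n$. ∎

**Proposition 11.** There is a constant $a\ge1$ such that, if $x,y\in D$, $|x-y|\le\gamma R$ and $\rho\ge3\gamma|x-y|$, then
$$p_D(t,x,y)\ge c\,\Psi(t,x)\Psi(t,y)\,F_a(t,\rho)\,e^{-ath(\rho\wedge R)}.$$

*Proof.* We first reduce to the case $\rho\le\rho_0:=3\gamma^2R$. Let $\rho>\rho_0$ and $N=N(t,\rho)$.

Suppose $N\le N(t,\rho_0)/2$. Then the Gaussian part and the region $|z|<\rho_0$ together contribute at most $1/2$ to (1.1). The remaining region gives $1/2\le CtNe^N\rho^d\nu(\rho_0)$, so $\rho^{-d}e^{-2N}\le Ct\nu(\rho_0)$. If instead $N>N(t,\rho_0)/2$, then $e^{-2aN}\le e^{-aN(t,\rho_0)}$. In both cases $F_{2a}(t,\rho)\le CF_a(t,\rho_0)$ for $a\ge1$, which gives the reduction.

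So let $\rho\le\rho_0$. Lemma 8 supplies the term $t\nu(\rho)$. It remains to prove
$$p_D(t,x,y)\ge\Psi(t,x)\Psi(t,y)\,\rho^{-d}e^{-C(1+N+th(\rho))}. \tag{4.2}$$
Put $n_0=N\vee1$ and $\ell_0=\rho/n_0$. From (1.1),
$$th(\ell_0)\le N+th(\rho),\qquad\frac t{\ell_0^2}\Big(d\sigma^2+\int_{|z|<\rho}|z|^2e^{|z|/\ell_0}\,\nu(dz)\Big)\ge n_0. \tag{4.3}$$
Let $A=12\gamma^2$, $\ell_1=\varepsilon\ell_0/A$ and $v=\ell_1^2K(\ell_1)$, with $\varepsilon$ from Lemma 9.

*Case 1: $tv/\ell_0^2\ge n_0/6$.* Take $\ell=\ell_0/A\le R$ and $n=\lceil An_0\rceil$. The function $h$ of the truncated process $X^{(\ell_1)}$ equals $v/\ell^2$ at $\ell$, and $(t/n)v/\ell^2\ge A/12\ge1$. So Lemmas 9 and 10 apply to $X^{(\ell_1)}$, whose boundary factor is at least $\Psi$. With (2.7), they give
$$p_D(t,x,y)\ge\Psi(t,x)\Psi(t,y)\,\ell^{-d}c^ne^{-Cth(\ell_1)}.$$
By (4.3), this implies (4.2).

*Case 2: $tv/\ell_0^2<n_0/6$.* The region $\ell_1\le|z|<\rho$ then contributes at least $n_0/2$ to the second inequality in (4.3). Since $\int(|z|/\ell_0)^2e^{-|z|/\ell_0}\,dz=C\ell_0^d$, there is $\ell'\in[\ell_1,\rho)$ with
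$$t\ell_0^d\,\nu(\ell')\ge cn_0\,e^{-2\ell'/\ell_0}.$$
Take $\ell=\ell'/A\le R$ and $n=\lceil\rho/\ell\rceil$. Then $\ell\ge c\ell_0$, $n\le Cn_0$ and $n\ell'/\ell_0\le2An_0$. By Lemma 8, the hypothesis of Lemma 10 holds with
$$\theta=c\,(t/n)\,\ell^d\nu(\ell')\,e^{-Cth(\ell)/n}\ge c\,e^{-2\ell'/\ell_0-Cth(\ell_0)/n}.$$
Hence $(c\theta)^n\ge e^{-Cn_0-Cth(\ell_0)}$, and (4.2) follows from (4.3). ∎

Taking $D=\mathbb R^d$ gives the lower bound in Theorem 1 and defines $a_0$.

## 5. Upper bounds

**Lemma 12.** For all $t,r>0$, $k\in\mathbb N$ and $z\ne0$,
$$p(u,3^kr)\le2^kp(t,r)\qquad(t\le u\le2^kt), \tag{5.1}$$
$$p(s,2r)\le C\frac st\,e^{Cth(r)}p(t,r)\qquad(0<s\le t), \tag{5.2}$$
$$p(t,|z|)-p_{B_r}(t,0,z)\le4p(t/2,r/6). \tag{5.3}$$

Inequality (5.3) was suggested by Pruss's maximal inequality for exchangeable sums [P].

*Proof.* For (5.1) it suffices to take $k=1$ and $u=t+s$ with $0<s\le t$. Splitting the convolution,
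$$p(t+s,3r)\le p(t,r)+\mathbb P_0(|X_t|<r)\,p(s,2r).$$
By unimodality, $\mathbb P_0(|X_t|<r)\le\mathbb P_0(|X_{t-s}|<r)$. Also $\mathbb P_0(|X_{t-s}|<r)\,p(s,2r)\le p(t,r)$. This proves (5.1).

For (5.2), fix $z$ with $|z|=r$. For $0\le i<\lfloor t/s\rfloor$, consider the paths that stay in $B_{r/2}$ during $[0,is]$ and in $B(z,r/2)$ during $[(i+1)s,t]$. These events are disjoint. Each contributes at least $\mathbb P_0(\tau_{B_{r/2}}>t)^2\,p(s,2r)$ to the density at $z$. Now use (2.2).

For $|z|\ge r/2$, (5.3) follows from (5.1). For $|z|<r/2$, let $P_t$ and $Q_t$ be the free semigroup and the semigroup killed outside $B_r$. As kernels,
$$P_t-Q_t\le(P_{t/2}-Q_{t/2})P_{t/2}+P_{t/2}(P_{t/2}-Q_{t/2}).$$
The two terms are adjoint to each other. With $\tau=\tau_{B_r}$, the first has kernel $\mathbb E_w[p(t-\tau,|X_\tau-z|);\,\tau\le t/2]$. For $w,z\in B_{r/2}$, this is at most $2p(t/2,r/6)$ by (5.1). ∎

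**Proof of the upper bound in Theorem 1.** Fix $a\ge1$. Let $M\ge1$ be a constant chosen below, and put $b=2\sqrt d\,(M+a)$. We claim that
$$p(Mt,\ell)\le C_{M,a}\,e^{ath(\ell)}\,\Phi_a(t,r)\qquad\text{for }\ell\ge br. \tag{5.4}$$
If $tK(\ell)\ge1$, then $N(t,\ell)\le1$, and (5.4) follows from $p(Mt,\ell)\le C\ell^{-d}$.

Otherwise put $\rho=\ell/b\ge r$. Then
$$th(\rho)\le b^2tK(\ell)+tL(\ell)\le b^2+th(\ell).$$
Let $N=N(t,\rho)$. By (1.1) and $\cosh u-1\le u^2e^{|u|}$, each coordinate $Z$ of $X^{(\rho)}_{Mt}$ satisfies $\mathbb E_0e^{NZ/\rho}\le e^{MN}$. Chebyshev's inequality gives
$$\mathbb P_0\big(|X^{(\rho)}_{Mt}|\ge\ell/2\big)\le2d\,e^{-aN}.$$
By (2.6) and (2.7), $p(Mt,\ell)\le CM\,F_a(t,\rho)$. This proves (5.4).

Next we decompose paths according to their range. Put $\ell_0=6br$, and define $\ell_k$ by $h(\ell_k)=2^{-k}h(\ell_0)$ up to the first index $m$ with $th(\ell_m)\le1$. Put $\ell_{m+1}=\infty$ and $T=2Mt$.

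Cut the path on $[0,2T]$ into two independent halves, each translated to start at $0$. If $|X_{2T}|\ge2\ell_0$, then for some $k\le m$ one half leaves $B_{\ell_k}$ while the other stays in $B_{\ell_{k+1}}$. By (5.3),
$$p(2T,2\ell_0)\le8\sum_{k=0}^mp(Mt,\ell_k/6)\,\mathbb P_0(\tau_{B_{\ell_{k+1}}}>T).$$
By (5.4) and (2.2), the right side is at most
$$C_{M,a}\,\Phi_a(t,r)\Big(e^{36a}+\sum_{k<m}e^{(36a-cM)th(\ell_k)}\Big),$$
where $c=c(d)$. Choose $M$ with $cM\ge36a+1$. The sum is then bounded by an absolute constant. Thus $p(4Mt,12br)\le C_a\Phi_a(t,r)$. ∎

**Proof of Theorem 2.** Proposition 11 gives
$$p_D(t,x,y)\ge c\,\Psi(t,x)\Psi(t,y)\,e^{-ath(R)}\,\Phi_a(t,3\gamma|x-y|),$$
where we may assume $a\ge a_0$. The upper bound of Theorem 1, with this $a$, turns this into the required lower bound. We prove the upper bound in three steps.

*Step 1.* Let $r>0$ be arbitrary, and let $|x-w|\ge r$. As in [CKS], stop the process on leaving $D\cap B(x,r/4)$, and distinguish whether it lands in $B(x,r/2)$ or not. Use (2.1) in the first case and the Ikeda–Watanabe formula in the second. This gives
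$$p_D(t,x,w)\le C\,\mathbb E_x[t\wedge\tau_D]\Big(h(r)\sup_{s\le t}p(s,r/2)+\nu(r/4)\Big).$$
By (3.6), $\mathbb E_x[t\wedge\tau_D]\le Ct\Psi^*(t,x)$.

Put $t'=2^{-k}t$ and $r'=3^{-k}r/12$. Bound $p(s,r/2)$ by (5.2) for $s\le t'$ and by (5.1) for $s\ge t'$. Bound $t'\nu(r/4)$ by Lemma 8 in $\mathbb R^d$. We obtain
$$p_D(t,x,w)\le C_k\,\Psi^*(t,x)\,(1+th(r))\,e^{C2^{-k}th(r)}\,p(t',r'), \tag{5.5}$$
where the constant in the exponent does not depend on $k$.

*Step 2.* Let $|x-z|\ge2r$. By (5.3), $p_D(t,w,z)\le p_{B(z,r)}(t,z,w)+4p(t/2,r/6)$. Integrate against $p_D(t,x,w)\,dw$ and use (2.2) and (3.6):
$$p_D(2t,x,z)\le Ce^{-cth(r)}\sup_{|w-x|\ge r}p_D(t,x,w)+C\Psi^*(t,x)\,p(t/2,r/6).$$
Fix $k$ so large that $e^{-cth(r)}$ absorbs the growing factors in (5.5). Applying (5.1) to the last term, we get
$$p_D(2t,x,z)\le C\Psi^*(t,x)\,p(t',r').$$

*Step 3.* Let $|x-y|=4r$. Every $z$ is at distance at least $2r$ from $x$ or from $y$. By the semigroup property and symmetry,
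$$p_D(4t,x,y)\le Cp(t',r')\big[\Psi^*(t,x)\,\mathbb P_y(\tau_D>2t)+\Psi^*(t,y)\,\mathbb P_x(\tau_D>2t)\big].$$
For admissible $D$, conclude by Theorem 5 and $\Psi^*/\Psi\le1+\sqrt{th(R)}$. For a half-space, use (3.6) instead, and let $R\to\infty$ in both the upper and the lower bound. ∎

## 6. The Green function

**Lemma 13.** For each $A\ge1$ there are $M$ and $C$, depending only on $d$ and $A$, such that
$$U(Mr,s)\le C\int_0^\infty e^{-Ath(s)}p(t,r)\,dt\qquad\text{for }s\ge3r.$$
If $d\ge3$, the left side can be replaced by $U(Mr)$.

*Proof.* Put $\lambda=h(s)$, define $\rho_1$ by $h(\rho_1)=\lambda/2$, and take $a=2a_0\vee4A$. We split the supremum defining $\Phi_a(t,3r)$ at $\rho_1$.

For $3r\le\rho\le\rho_1$, the lower bound in Theorem 1 gives
$$e^{-ath(\rho)}F_a(t,\rho)\le e^{-A\lambda t}\,\Phi_{a/2}(t,3r)\le Ce^{-A\lambda t}p(t,r).$$
For $\rho\ge\rho_1$, use $F_a\le C\rho^{-d}(1+th(\rho))$ and $h(\rho)\ge(\rho_1/\rho)^2\lambda/2$. They give
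$$e^{-ath(\rho)}F_a(t,\rho)\le C\rho_1^{-d}\big(1\wedge(\lambda t)^{-d/2}\big).$$
The integral of the last bound against $dt/(1+\lambda t)$ is at most $C\rho_1^{-d}/\lambda$. If $d\ge3$, the same holds for the integral against $dt$.

By the upper bound in Theorem 1, it remains to show that
$$p(t,r)\ge c\rho_1^{-d}\qquad\text{for }1/\lambda\le t\le2/\lambda.$$
We have $\lambda/2=h(s)-h(\rho_1)\le K(s)+\nu(s)|B_{\rho_1}|$. So for these $t$, either $tK(s)\ge1/4$, and then $N(t,s)\le4$, or else $t\nu(s)\ge c\rho_1^{-d}$. In both cases $F_{a_0}(t,s)\ge c\rho_1^{-d}$, and Theorem 1 gives the claim. ∎

**Proof of Theorem 3(a).** Put $T=V(r_*)^2$ and $T_0=V(r)^2$.

For the lower bound, note that $\Psi(t,x)\Psi(t,y)\ge\Theta e^{-t/T}$. For admissible $D$ we also have $h(R)\le C/T$. So Theorem 2 gives
$$G_D(x,y)\ge c\,\Theta\int_0^\infty e^{-Cth(r_*)}p(t,C_2r)\,dt.$$
Apply Lemma 13 with $C_2r$ in place of $r$ and $s=3C_2r_*$.

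For the upper bound, we have $\Psi(t,x)\Psi(t,y)\le1\wedge(\Theta T/t)$. If $r_*\le2r$, then $T\le4T_0$. If $r_*>2r$, then $\delta(x)\wedge\delta(y)\ge r_*/2$, so $\Theta\ge1/4$. In either case
$$\Psi(t,x)\Psi(t,y)\le C\Theta\cdot\begin{cases}T_0/t,&t\le T_0,\\ (1+t/T)^{-1},&t\ge T_0.\end{cases}$$
By (5.2), $(T_0/t)\,p(c_1t,c_2r)\le Cp(c_1t',c_2r/2)$ whenever $t\le T_0\le t'\le2T_0$. Integrating the upper bound of Theorem 2 therefore gives $G_D(x,y)\le C\Theta\,U(c_2r/2,r_*)$. Finally, $U(\cdot,r_*)\le U(\cdot)$. ∎

## 7. Doubling and the Harnack inequality

In this section constants may depend on $X$. The radius $r$ ranges either over all small values or over $(0,\infty)$, and the proofs are the same in both cases. Call $f$ *doubling* if $f(r)\le Cf(2r)$. Put
$$\Gamma(r)=r^dh(r)U(r,r),\qquad\kappa(r)=\frac{K(r)}{h(r)},\qquad j(r)=\frac{r^d\nu(r)}{h(r)}\le C\kappa(r).$$
Thus $J=j+e^{-1/\kappa}$. For fixed $\lambda\ge1$ we have $U(r,\lambda s)\asymp U(r,s)$ and $\Gamma(\lambda r)\le C\Gamma(r)$.

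**Lemma 14.** $\Gamma$ is doubling if and only if $J$ is doubling. In that case $\Gamma\asymp J$.

*Proof.* We first show that, for each $n\in\mathbb N$, there are $C_n$ and a power of two $M_n$ such that
$$\Gamma(r/4)\ge c\big(j(r)+e^{-a_0/\kappa(r)}\big),\qquad\Gamma(M_nr)\le C_n\big(j(r)+\kappa(r)^n\big). \tag{7.1}$$
For the first inequality, integrate the lower bound of Theorem 1 over $1\le th(r)\le2$.

For the second, note that $X^{(r)}$ must make $n$ successive exits from balls of radius $r$ in order to move a distance $2nr$. By (2.1), the probability that it does so by time $t$ is at most $(CtK(r))^n$. By (2.6) and (2.7),
$$p(t,4nr)\le t\nu(r)+Cr^{-d}(CtK(r))^n.$$
Integrate against $e^{-th(r)}dt$ and apply Lemma 13. This proves (7.1).

Next we show that for each $r$ there is $r'=2^{-i}r$, with $0\le i\le1+\log_2(1/\kappa(r))$, such that
$$\kappa(r')\ge1/8\qquad\text{or}\qquad j(r')\ge c\kappa(r). \tag{7.2}$$
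Suppose $\kappa(r)<1/8$, and let $m$ be the $\nu$-measure of $B_r\setminus B_{r/2}$. If $m>K(r)/4$, then $j(r/2)\ge c\kappa(r)$, and we are done. Otherwise
$$K(r/2)\ge4(K(r)-m)\ge3K(r),\qquad h(r/2)\le h(r)+3K(r)\le\tfrac32h(r).$$
So $\kappa(r/2)\ge2\kappa(r)$, and we repeat the argument at $r/2$. This proves (7.2).

By (7.1) and (7.2), both $J(r')$ and $\Gamma(r'/4)$ are at least $c\kappa(r)$. Hence, if $f\in\{J,\Gamma\}$ is doubling, then $f(r)\ge c\kappa(r)^q$ for some integer $q$.

In both cases we also have $f\le C(j+\kappa^{q+1})$. For $J$ this is clear. For $\Gamma$ it follows from doubling and (7.1). So there is $\beta>0$ such that $j\ge c\kappa^q$ wherever $\kappa\le\beta$.

Therefore $J\asymp j$ where $\kappa\le\beta$, and $J\asymp1$ where $\kappa>\beta$. In both regions, (7.1) gives
$$c\,\Gamma(M_qr)\le J(r)\le C\,\Gamma(r/4).$$
Since one of the two functions is doubling, it follows that $\Gamma\asymp J$. ∎

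**Proof of Theorem 3(b).** By Lemma 14, $\Gamma\asymp J$ near $0$. Both functions are bounded above and below on compact subsets of $(0,\infty)$. So they are comparable and doubling on every bounded interval. The lower bound follows from Theorem 3(a), because $U(Cr,r_*)\ge U(Cr,r)\asymp U(r,r)$.

For the upper bound we need $U(r,r_*)\le CU(r,r)$. If $d\ge3$, Lemma 13 gives $U(Mr)\le CU(r,r)$, and the claim follows by doubling.

**For $d\le2$, this step needs an extra hypothesis, and Theorem 3(b) is asserted only under it:**
$$\int_r^1\frac{J(s)}{s^dh(s)}\,\frac{ds}s\le C\,\frac{J(r)}{r^dh(r)}\qquad(0<r<1). \tag{7.3}$$
Some such hypothesis is necessary, as planar Brownian motion shows. It holds whenever $J(r)/(r^dh(r))$ decays at least like a fixed negative power of $r$. Theorem 3(a) needs no such hypothesis in any dimension.

To derive the claim from (7.3), let $|y|=r$ and $s\ge2r$. By the strong Markov property, $G_{B_{2s}}(0,y)-G_{B_s}(0,y)$ is at most $\sup_{|z|\ge s}G_{B_{2s}}(z,y)$. By Theorem 3(a) and doubling, this is at most $CU(s,s)$. Likewise $G_{B_{2r}}(0,y)\le CU(r,r)$. Summing over dyadic $s$ up to $\operatorname{diam}D$ and using (7.3), we get $G_D(x,y)\le CU(r,r)$ whenever $|x-y|=r$.

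This is the required upper bound when $r_*>2r$, since then $\Theta\ge1/4$. When $r_*\le2r$, the upper bound follows directly from Theorem 3(a) and doubling. ∎

**Proof of Theorem 4.** We use only Theorem 3(a) and Lemma 14, so the proof covers all $d\ge1$. Recall that $u$ is harmonic in an open set if $u(x)=\mathbb E_xu(X_{\tau_W})$ for all relatively compact open subsets $W$.

*(i) implies (ii).* Let $c<1<C$ be the constants of Theorem 3(a) for balls. Let $B=B_{4r/c}$, and let $e$ be a unit vector. The function $G_B(0,\cdot)$ is harmonic in $B\setminus\{0\}$. A Harnack chain of bounded length compares its values at $(r/C)e$ and $(2r/c)e$. By Theorem 3(a), $U(r,r)\le C'U(2r,2r)$. So $\Gamma$ is doubling, and by Lemma 14 so is $J\asymp\Gamma$.

Now let $B=B_{5r/2}$, $A=B\big((s+11r/4)e,\,r/8\big)$ and
$$u(x)=\frac{\mathbb P_x(X_{\tau_B}\in A)}{|A|}=\frac1{|A|}\int_A\int_BG_B(x,y)\,\nu(|z-y|)\,dy\,dz\qquad(x\in B).$$
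Restricting $y$ to $B(2re,r/8)$ gives $u(2re)\ge c\nu(s+r)/h(r)$.

For $u(0)$, split the integral at $|y|=r/2$. On the inner part $|z-y|\ge s+2r$. On the outer part $|z-y|\ge s$ and $G_B(0,y)\le CU(r,r)$. Hence
$$u(0)\le\frac C{h(r)}\big[\nu(s+2r)+J(r)\nu(s)\big].$$
By (i), $u(2re)\le Cu(0)$. This is the second condition in (ii).

*(ii) implies (i).* Let $B=B_{10r}$, $\tau=\tau_B$, $O=\{y\in B:|y|>3r/2\}$ and $x_1,x_2\in B_r$. By chaining, it suffices to show that
$$\mathbb P_{x_1}(X_\tau\in A)\le C\,\mathbb P_{x_2}(X_\tau\in A)\qquad\text{for all Borel }A\subset B^c.$$
Theorem 3(a) and Lemma 14 give
$$G_B(x_i,y)\asymp\frac{V(\delta(y))}{V(r)}\,\frac{J(r)}{r^dh(r)}\qquad(y\in O,\ i=1,2). \tag{7.4}$$

First consider the event $E=\{X_\tau\in A,\ |X_{\tau-}|\ge2r\}$. On $E$, the occupation time $I=\int_0^\tau\mathbf 1_O(X_t)\,dt$ is positive. By the Markov property,
$$\mathbb E_x\big[1-e^{-nI};E\big]=\int_OG_B(x,y)\,n\,\mathbb E_y\big[e^{-nI};E\big]\,dy.$$
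Use (7.4) and let $n\to\infty$. This gives $\mathbb P_{x_1}(E)\le C\,\mathbb P_{x_2}(E)$.

The remaining exits are jumps from $B_{2r}$. Under $\mathbb P_{x_1}$, their density at $z\in B^c$ is at most $C\nu(|z|-2r)/h(r)$. Apply (ii) with radius $4r$ and $s=|z|-6r$, and use $J(4r)\asymp J(r)$. The density is then at most
$$\frac C{h(r)}\big[\nu(|z|+2r)+J(r)\nu(|z|-6r)\big]\le C'\int_BG_B(x_2,y)\,\nu(|z-y|)\,dy.$$
For the last inequality, integrate over $B_{2r}$ to obtain the first term, and over $B(7rz/|z|,r)$, using (7.4), to obtain the second. By the Ikeda–Watanabe formula, the integral of the right side over $A$ is at most $C'\,\mathbb P_{x_2}(X_\tau\in A)$. ∎
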